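\documentclass[a4paper,11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm2}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\rot}{\mathrm{rot}}
\numberwithin{equation}{section}

\begin{document}

\title{Blow-ups and log-symplectic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed stably almost-complex manifold of dimension at least six with a degree-two class of nonzero top power admits a log-symplectic structure after one blow-up, along a submanifold of codimension four. No symplectic form is assumed to exist. The singular locus is the mapping torus of a product of disjoint Dehn twists, whose number is read off from the Euler characteristic and the top Chern number.
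\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}
A Poisson structure $\pi$ on a manifold $X^{2n}$ is \emph{log-symplectic} if $\bigwedge^n\pi$ meets the zero section transversally. Off the hypersurface $Z$ where this section vanishes, $\pi$ is the inverse of a symplectic form, and that form has a logarithmic pole along $Z$. One calls $Z$ the \emph{singular locus}, and the structure \emph{bona fide} when $Z$ is nonempty. No Poisson structure degenerates more mildly, and a basic problem is to find the closed manifolds on which such structures exist \cite{Cav17,CK19,FMM17,GMP14,MO14}.

Two kinds of obstruction are known. An orientable log-symplectic manifold is folded-symplectic \cite[Section 6]{CK19}, hence stably almost-complex \cite{CGW00}. If it is also closed and bona fide, it has degree-two classes $a$ and $b$ with $b^2=0$ and $a^{n-1}b\neq0$ \cite{Cav17,MO14}. In the other direction, there is an $h$-principle for open manifolds \cite{FMM17}, and four-dimensional examples are plentiful. In higher dimensions one meets a real difficulty. After a small deformation the singular locus is a symplectic mapping torus, so each example contains a closed symplectic manifold of dimension $2n-2\geq4$. The published constructions known to us accordingly start from symplectic manifolds or from log-symplectic manifolds of lower dimension.

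In this paper we prove an existence theorem, in every dimension at least six, whose hypotheses are purely homotopy-theoretic. We begin by recalling its closest predecessors.

\subsection*{Symplectic geometry}
Donaldson \cite{Don96,Don99} showed that a closed symplectic manifold with integral class has symplectic hypersurfaces, and indeed Lefschetz pencils. After blowing up the base locus a fiber has trivial normal bundle, and then the blow-up is bona fide log-symplectic by \cite[Theorem 5.1]{Cav17}. This argument needs a symplectic form to begin with. It is an open conjecture that for $n\geq3$ an almost-complex structure and a class with $a^n>0$ suffice to provide one \cite[Conjecture 6.1]{Eli15}. Towards this, Eliashberg--Murphy \cite{EM23} proved an $h$-principle for cobordisms with an overtwisted negative end. They deduced that an almost-complex manifold has a symplectic form with one conical singularity after connected sum with a closed symplectic manifold. Fine--Panov \cite{FP21} showed that every closed oriented manifold of even dimension is dominated by a symplectic one.

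\subsection*{Achiral Lefschetz fibrations}
In dimension four one can do without the symplectic form by allowing critical points of negative sign. Etnyre--Fuller \cite{EF06} found achiral Lefschetz fibrations on all closed oriented four-manifolds after surgery on a circle. When the fiber is homologically essential, a curve in the base separating positive from negative critical values yields a folded-symplectic structure \cite{Bay06} and a log-symplectic one \cite{Cav17,CK19}. These arguments rely on the fibers being surfaces, which are symplectic for free.

\subsection*{Log-symplectic geometry}
Our main result is that the log-symplectic consequence of Donaldson's theorem holds without its symplectic hypothesis (see Theorem \ref{thm:main}).

\begin{thm2}
Let $X^{2n}$, $n\geq3$, be a closed connected stably almost-complex manifold, and let $a\in H^2(X;\Z)$ satisfy $a^n\neq0$. For all large $k$ there is a codimension-four submanifold $B\subset X$, dual to $k^2a^2$, such that the blow-up $\Bl_BX$ admits a bona fide log-symplectic structure.
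\end{thm2}

Here $B$ has normal bundle $L^k\oplus L^k$, where $c_1(L)=a$, just like the base locus of a pencil. Some modification of $X$ is unavoidable in this generality: for instance $\C P^n$ has no nonzero degree-two class of square zero. In dimension six the statement becomes an equivalence (see Corollary \ref{cor:six}).

\begin{thm2}
A closed connected oriented six-manifold whose cubic form is not identically zero has a log-symplectic blow-up along a surface if and only if $W_3=0$.
\end{thm2}

We also describe the singular locus. Orient $X$ so that $a^n>0$, and define the \emph{defect} of a stable complex structure to be the integer
\begin{equation}\label{eq:defect}
q=\tfrac{(-1)^n}{2}\bigl(\chi(X)-c_n[X]\bigr).
\end{equation}
It vanishes exactly when the structure comes from an almost-complex one, which is the setting of the conjecture above. We treat every positive value as Theorem \ref{thm:defect}.

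\begin{thm2}
For a stable complex structure of defect $q\geq1$, the singular locus in $\Bl_BX$ can be taken to be the mapping torus of the product of the Dehn twists along $q$ disjoint Lagrangian spheres in a closed symplectic manifold $F$. This $F$ is embedded in $X$ as a hypersurface dual to $ka$.
\end{thm2}

The proof has two parts. First we show, by induction on the dimension, that $X$ contains a codimension-two submanifold which is symplectic in the class $a$ (Theorem \ref{thm:divisor}). By \cite{EM23}, $X$ is then symplectic away from $q$ balls with overtwisted concave boundary, which we call holes. Second, we pass a Donaldson hypersurface close to the holes, in such a way that each hole is joined to it by an embedded Lagrangian cylinder. After the blow-up these cylinders let us treat the holes as negative critical points of a Lefschetz fibration, and so put them on the negative side of a singular locus.

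That last step adapts the idea of \cite{Bay06,Cav17,CK19} recalled above. The flexibility we use is that of \cite{BEM15,CMP19,EM23,Mur12}. Our sections near a contact boundary come from \cite{AGM01,Aur97,Don96,Moh}, and are close in spirit to those of Giroux--Pardon \cite{GP17}.

\begin{rem}
We do not decide whether $X$ itself is log-symplectic when it has classes with $b^2=0$ and $a^{n-1}b\neq0$. A leaf of the singular locus has trivial normal bundle, so its Pontryagin classes are those of $X$. Our hypersurfaces have first Pontryagin class $p_1(X)-k^2a^2$ with $k$ large, and the blow-up is what corrects this. Nor do we construct a Lefschetz fibration on all of $\Bl_BX$.
\end{rem}

Manifolds are oriented and contact structures cooriented. We write $L$ for a Hermitian line bundle with $c_1(L)=a$. A symplectic form \emph{has class $a$} if $[\omega]=2\pi a$, so that $L$ has a unitary connection of curvature $-i\omega$. We pass freely between nondegenerate two-forms and the almost-complex structures they tame. Except for singular loci and contact boundaries, a \emph{hypersurface} has real codimension two.

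\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects what we need on hypersurfaces and contact boundaries. In Section \ref{sec:donaldson} we construct closed Donaldson hypersurfaces in manifolds with concave boundary. Section \ref{sec:divisors} contains the induction which proves Theorem \ref{thm:divisor}. In Section \ref{sec:log} we construct the log-symplectic structures.

\section{Hypersurfaces, caps and holes}
\label{sec:prelim}
In this section we set up the cut-and-paste operations used later. For Weinstein handles we refer to \cite{CE12}.

\subsection{Complex hypersurfaces}

\begin{lem}\label{lem:complex}
Let $M^{2m}$ be a closed connected hypersurface in an almost-complex manifold $(X,J)$, with normal line bundle $\nu$. Then $\chi(M)-c_m(TX-\nu)[M]$ is even. If it is zero, $J$ can be deformed near $M$ so that $M$ becomes a complex submanifold.
\end{lem}
\begin{proof}
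For dimension reasons there is a complex embedding $\iota_1\colon\nu\to TX|_M$. Let $\iota_0$ be the embedding as the normal bundle. The Stiefel manifold $V_2(\R^{2m+2})$ is $(2m-1)$-connected. Its group $\pi_{2m}$ is infinite cyclic, generated by a sphere over which the orthogonal complement is $TS^{2m}$. So a single integer obstructs a homotopy from $\iota_0$ to $\iota_1$. Twice this integer is the difference of the Euler numbers of the two quotient bundles, which is the number in the statement. A homotopy extends to a path of automorphisms of $TX$ supported near $M$, and we use it to transport $J$.
\end{proof}

A connection on a line bundle over an almost-complex manifold makes the total space almost-complex, by lifting $J$ horizontally. We call such a structure of \emph{bundle type}. Near a complex hypersurface, any $J$ can be deformed to bundle type. The next lemma is a form of the usual construction of symplectic branched covers; compare \cite{Aur00}.

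\begin{lem}\label{lem:cover}
Let $(M,J)$ be closed, and let $\omega$ be a symplectic form taming $J$ on a compact domain $N\subset M$. Let $s$ be a transverse section of $L^k$ whose oriented zero set $D$ is a symplectic submanifold of $\inte N$. Put
\[
M_k=\{y\in L: y^k=s\},\qquad p\colon M_k\to M.
\]
After deforming $J$ near $D$, keeping it tamed, $M_k$ is a complex submanifold of $L$ for a structure of bundle type, and $p$ is holomorphic. On $p^{-1}(N)$ its almost-complex structure is tamed by a symplectic form which is cohomologous to $p^*\omega$, and equal to it outside an arbitrarily small neighbourhood of $p^{-1}(D)$.
\end{lem}
\begin{proof}
Choose a retraction of a neighbourhood onto $D$ whose fibers are $\omega$-orthogonal to $D$, and identify $L$ there with the pullback of $L|_D$. Then $s$ identifies the neighbourhood with one of the zero section in $L^k|_D$, and becomes the tautological section. Take the connection on $L$ to be pulled back from $D$ and take $J$ of bundle type near $D$. Then $J$ is still tamed, and $\bar\partial s=0$ near $D$. Subtracting $\bar\partial s/ks$ from the connection on $M\setminus D$ gives $\bar\partial s=0$ everywhere. Hence $M_k$ is complex and $p$ is holomorphic.

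Near $p^{-1}(D)$ the cover is a neighbourhood of the zero section in $L|_D$. Choose a one-form $\gamma$ supported there such that $d\gamma$ is positive on the fibers along the zero section. The form $p^*\omega(v,Jv)$ is positive off $\ker dp$, and $d\gamma(v,Jv)$ is positive on $\ker dp\setminus0$. By the compactness argument of Thurston and Gompf (see \cite[Section 3]{CK19}), $p^*\omega+\varepsilon\,d\gamma$ tames for small $\varepsilon>0$.
\end{proof}

\subsection{Caps}
A \emph{cap} is a compact symplectic manifold all of whose boundary components are concave. Our source of caps is the following result.

\begin{thm}[{\cite[Theorem 1.1]{EM23}}]\label{thm:em}
Let $(W^{2n},\eta)$, $n\geq2$, be a connected almost-symplectic cobordism between nonempty contact manifolds. Assume that some component of the negative end is overtwisted, and if $n=2$ that some component of the positive end is too. Then $W$ is a Liouville cobordism between these contact manifolds, for a form $\lambda$ with $d\lambda$ homotopic to $\eta$ relative to the boundary.
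\end{thm}

Let $\Lambda'$ be a parametrized Legendrian sphere in a contact manifold $Y'$ of dimension $2n-1$. We write $V(\Lambda')$ for the Weinstein cobordism with a single $n$-handle whose positive end is $Y'$ and whose belt sphere is $\Lambda'$. Its negative end is the result of contact $(+1)$-surgery along $\Lambda'$. That end is overtwisted if $n\geq3$ and $\Lambda'$ is loose \cite[Theorem 1.1]{CMP19}, or if $n=2$ and $\Lambda'$ is a stabilization \cite{Ozb05}.

\begin{defn}\label{defn:divisor}
Let $X$ be closed and connected, let $a\in H^2(X;\Z)$, and let $J$ be an almost-complex structure defined away from finitely many disjoint balls. A \emph{divisor} is a nonempty closed complex hypersurface $G$ in the domain of $J$, dual to a positive multiple of $a$, together with a symplectic form on $G$ of class $a|_G$ taming $J$. If $\dim X=4$ we require in addition that $X\setminus G$ contains a punctured $S^2\times S^2$ on which $c_1(J)$ vanishes.
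\end{defn}

Note that $X$ itself is not assumed to be symplectic.

\begin{prop}\label{prop:cap}
Let $G$ be a divisor in $X$. Let $H\subset X\setminus G$ be a nonempty compact domain with connected complement, which contains the balls where $J$ is undefined and, in dimension four, misses the punctured $S^2\times S^2$. Assume that $\partial H$ has an overtwisted contact structure compatible with $J$. Then $N=X\setminus\inte H$ is a cap with this contact boundary, for a form $\omega$ of class $a$ homotopic to $J$ relative to the boundary. On $N\setminus G$ the form $\omega$ has a primitive which induces the contact structure on $\partial H$.
\end{prop}
\begin{proof}
Let $G$ be dual to $ka$. Choose a connection form $\Theta$ on its normal circle bundle with $d\Theta=-k\omega_G$, and let $\rho$ be half the squared norm on the normal bundle. Put $\lambda=(\rho-1)\Theta/k$. Then $d\lambda$ extends to a symplectic form on the disc bundle $\nu=\{\rho\leq\frac12\}$, which we may assume tames $J$. The Liouville field $(\rho-1)\partial_\rho$ points into $\nu$.

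In dimension at least six, apply Theorem \ref{thm:em} to $N\setminus\inte\nu$, with positive end $\partial\nu$. After adding a piece of symplectization and multiplying by a constant, the Liouville form agrees with $\lambda$ near $\partial\nu$. The resulting symplectic form has a primitive off $G$ with residue $-1/k$, so it has class $a$.

In dimension four, take a Legendrian unknot $\Lambda'$ with $\tb=-3$ and $\rot=0$ in a Darboux ball of $\partial\nu$, and let $T=V(\Lambda')$. This is the boundary sum of a collar and a disc bundle over $S^2$ of Euler number $\pm2$, and $c_1(T)$ vanishes on the sphere. Using the diagonal or antidiagonal of $S^2\times S^2$, embed $T$ next to $\nu$. Relative to $\partial\nu$, the only obstruction to a homotopy between $J$ and the structure of $T$ is half the difference of the Chern numbers on that sphere, which is zero. The negative end of $T$ is overtwisted. So Theorem \ref{thm:em} applies to the rest of $N$, and we conclude as before.
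\end{proof}

\subsection{Holes}
We say that an immersed Lagrangian in a manifold with concave boundary $Y$ is \emph{cylindrical} if it meets $Y$ exactly in its boundary, and near $Y$ is embedded and tangent to the Liouville field.

\begin{lem}\label{lem:nbhd}
Let $\Delta$ be a compact cylindrical Lagrangian with only transverse double points. Then $Y\cup\Delta$ has an arbitrarily small regular neighbourhood which is a Liouville cobordism with negative end $Y$.
\end{lem}
\begin{proof}
Around each double point choose a Darboux ball in which the branches are $\R^n$ and $i\R^n$, with the radial Liouville field. Remove these balls and a collar of $Y$. What remains of $\Delta$ is an embedded Lagrangian $\Delta'$, tangent to the Liouville field near its Legendrian boundary.

Near $\partial\Delta'$ the Liouville form is $e^t(dz+p\,dx)$, where $x\in\partial\Delta'$. With $P=e^tp$ and $w=-e^tz$ it equals $\lambda_0-dw$, where $\lambda_0=P\,dx+w\,dt$ is the canonical form of $T^*\Delta'$. Extend these coordinates to a Weinstein neighbourhood of $\Delta'$. On it use the primitive $\lambda_0-d(f(t)w)$, where $f$ decreases from $1$ near $t=0$ to $0$. Its Liouville field is $P\partial_P+(1-f')w\partial_w+f\partial_t$ near the boundary and is fiberwise radial elsewhere. This field points out of the balls, the collar and a thin disc bundle over $\Delta'$. Take their union and round the corners.
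\end{proof}

\begin{defn}\label{defn:hole}
A \emph{hole} consists of a Weinstein domain $W$, a Legendrian sphere $\Lambda'\subset\partial W$ such that the negative end $Y$ of $V=V(\Lambda')$ is overtwisted, and a compact manifold $H$ with $\partial H=Y$. We write $\Lambda\subset Y$ for the attaching sphere of the handle, and put $\wh H=H\cup_YV$. Thus $\partial\wh H=\partial W$.
\end{defn}

\begin{lem}\label{lem:fill}
Let $H\subset X$ be a hole, and let $X\setminus\inte H$ be symplectic near $Y\cup\Delta$ with concave boundary $Y$, where $\Delta$ is an embedded cylindrical Lagrangian disc bounded by the parametrized sphere $\Lambda$. Then $H\subset X$ extends to an embedding of $\wh H$, symplectic on $V$ up to deformation, in which $\Delta$ is the core of the handle. If we replace $\wh H$ by $W$, the symplectic form extends over $W$.
\end{lem}
\begin{proof}
Rescale $V$ and add a piece of symplectization to its negative end, so that the two contact forms on $Y$ agree. By the Lagrangian neighbourhood theorem, a neighbourhood in $V$ of the union of $Y$ and the core is symplectomorphic to a neighbourhood of $Y\cup\Delta$. Moving the positive end backwards along the Liouville field shrinks $V$ into that neighbourhood. Finally $W$, scaled down and enlarged by a piece of symplectization, fits the new boundary.
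\end{proof}

We call this operation \emph{filling the hole}.

\section{Donaldson hypersurfaces in caps}
\label{sec:donaldson}
In this section we show that caps contain closed symplectic hypersurfaces. We need to control both how they link the boundary and how they meet a Lagrangian cone.

Let $(N,\omega)$ be a cap of dimension at least four, and let $L\to N$ have a unitary connection of curvature $-i\omega$. Write a collar of the boundary as $[r_0,r_1]\times Y$, where $r_0<1<r_1$, $\partial N=\{r_0\}\times Y$, and $\omega=d\lambda$ with $\lambda=r\alpha$.

\begin{prop}\label{prop:donaldson}
Suppose that for each $k$ there is a unit section $\sigma_k$ of $L^k$ over the collar with
\[
\nabla\sigma_k=(-ik\lambda+i\beta_k)\,\sigma_k,
\]
where the one-forms $\beta_k$ are uniformly bounded. Let $\Lambda\subset Y$ be a closed Legendrian, possibly empty, whose components are simply connected, and put $K=[r_0,1]\times\Lambda$. For all large $k$ there is a transverse section $s$ of $L^k$ such that
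\begin{itemize}
\item[i)] the zero set $F$ is a closed symplectic hypersurface in $\inte N$, and over $\partial N$ the section $s$ is homotopic to $\sigma_k$ through nowhere vanishing sections;
\item[ii)] $F\cap K=\{1\}\times\Lambda$, and $\partial_r$ is not tangent to $F$ there;
\item[iii)] $L^k|_F$ has a transverse section whose zero set $B$ is symplectic and disjoint from $K$.
\end{itemize}
\end{prop}

We first recall the analytic input. Fix a compatible $J$ which on the collar preserves $\xi=\ker\alpha$ and sends $r\partial_r$ to the Reeb field. A sequence of sections $t$ of $L^k\otimes\C^j$ is \emph{approximately holomorphic} if $|\nabla^it|=O(k^{i/2})$ for $i\leq2$ and $|\nabla^i\bar\partial t|=O(k^{i/2})$ for $i\leq1$. For a linear map $A$, let $m(A)$ be the minimum of $|\ell\circ A|$ over unit covectors $\ell$. The section $t$ is \emph{$\eta$-transverse} at a point if there $|t|\geq\eta$ or $m(\nabla t)\geq\eta\sqrt k$. It is \emph{$\eta$-transverse along $\xi$} if the same holds with $\nabla t|_\xi$ in place of $\nabla t$.

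\begin{thm}\label{thm:transv}
An approximately holomorphic sequence can be made $\eta$-transverse on a given compact set \cite{Don96,Aur97}, or $\eta$-transverse along the complex tangencies of a given compact real hypersurface \cite[Section 2.2]{Moh}, for some $\eta>0$ and all large $k$. This is done by adding an approximately holomorphic sequence $t'$ with $|t'|+k^{-1/2}|\nabla t'|$ as small as we like. Further, over a closed isotropic submanifold on which the $L^k$ are trivial, some approximately holomorphic sequence is bounded away from zero \cite{AGM01}.
\end{thm}

We also use Donaldson's criterion: if the antilinear part of $A$ satisfies
\begin{equation}\label{eq:criterion}
\|A^{0,1}\|<\tfrac13\,m(A),
\end{equation}
then $\ker A$ is symplectic, with its natural orientation. Indeed, for $v\in\ker A$ we have $|AJv|\leq2\|A^{0,1}\||v|$. So $Jv$ lies at distance less than $|v|$ from $\ker A$, and $\omega$ pairs $v$ positively with the projection of $Jv$. The same holds along the linear homotopy from $A$ to $A^{1,0}$.

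\begin{proof}[Proof of Proposition \ref{prop:donaldson}]
Identify $Y$ with the level $r=1$. Start with approximately holomorphic sections $s_1,s_2$ of $L^k$ whose norms are at least $c>0$ on $\Lambda$. Transversality is stable under small perturbations, so repeated use of Theorem \ref{thm:transv} lets us assume also that
\begin{itemize}
\item[a)] $s_1$ and the pair $(s_1,s_2)$ are $\eta$-transverse on $N$;
\item[b)] $s_1$, $s_2$ and $(s_1,s_2)$ are $2\eta$-transverse along $\xi$ on $Y$.
\end{itemize}
By the bound on second derivatives, b) holds with $\eta$ in place of $2\eta$ throughout the layer $|r-1|\leq k^{-3/4}$.

On $\Lambda$ we can write $-s_1/\sigma_k=e^u$, because its components are simply connected. As $\lambda$ vanishes on $\Lambda$, we have $|du|=O(\sqrt k)$, and we may take $|u|=O(\sqrt k)$. Extend $u$ to $Y$ using a fixed retraction onto $\Lambda$ and a fixed cutoff. Then $\operatorname{Re}u$ is bounded and $|du|=O(\sqrt k)$. Define
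\[
s_0=e^{u-k(r-1)}\sigma_k,\qquad s=\varphi(r)s_0+s_1,
\]
where $\varphi$ is a fixed cutoff, equal to $1$ on a neighbourhood of $[r_0,1]$ and to $0$ near $r_1$. We have
\begin{equation}\label{eq:peak}
\nabla s_0=\bigl(-k(dr+i\lambda)+O(\sqrt k)\bigr)s_0,
\end{equation}
and the form $dr+i\lambda$ is complex linear and vanishes on $\xi$.

For $r\leq1-k^{-3/4}$ the section $s_0$ is exponentially large. So $s$ has no zeros there, and it is homotopic to $\sigma_k$. Let $x$ be a zero of $s$. We check \eqref{eq:criterion} at $x$ for $\nabla s$, and also for $\nabla(s,s_2)$ if $s_2(x)=0$. In doing so we may rescale the two components separately. Fix $\delta>0$ small compared with $\eta$; the implied constants below do not depend on $\delta$.

If $x$ lies beyond the layer, then $\varphi s_0$ and its derivative are exponentially small at $x$, and a) gives the claim.

If $x$ lies in the layer and $|s_0(x)|\leq\delta$, then $|s_1(x)|\leq\delta<\eta$. By \eqref{eq:peak}, the antilinear parts of $k^{-1/2}\nabla s$ and $k^{-1/2}\nabla(s,s_2)$ are $O(\delta)+o(1)$. Their restrictions to $\xi$ differ by $O(\delta)$ from those for $s_1$ and $(s_1,s_2)$. By b) they have $m\geq\eta-O(\delta)$, and the claim follows.

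If $x$ lies in the layer and $|s_0(x)|\geq\delta$, note that $|s_0(x)|=|s_1(x)|$ is bounded. Thus
\[
k^{-1}\nabla s=-(dr+i\lambda)s_0+o(1).
\]
The leading term is complex linear, bounded below, and zero on $\xi$. If $s_2(x)=0$, then $k^{-1/2}\nabla s_2$ is bounded, has antilinear part $o(1)$, and has $m\geq\eta$ on $\xi$. So the pair $(k^{-1}\nabla s,k^{-1/2}\nabla s_2)$ has $m$ bounded below and antilinear part $o(1)$.

This proves i). It also proves iii) with $B=F\cap s_2^{-1}(0)$, given ii) and the fact that $s_2\neq0$ on $\Lambda$. For ii), let $y\in\Lambda$. By the choice of $u$ we have $s(1,y)=0$. For $r<1$,
\[
|s_0(r,y)|\geq|s_1(1,y)|+ck(1-r),\qquad|s_1(r,y)|\leq|s_1(1,y)|+O(\sqrt k)(1-r).
\]
Hence $|s(r,y)|\geq\frac12ck(1-r)$ for large $k$, which gives both assertions of ii).
\end{proof}

\section{Existence of divisors}
\label{sec:divisors}
In this section we provide the closed symplectic manifold from which the whole construction starts.

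\begin{thm}\label{thm:divisor}
Let $X^{2n}$, $n\geq3$, be closed and connected, let $J$ be an almost-complex structure on the complement of finitely many disjoint balls, and let $a\in H^2(X;\Z)$ satisfy $a^n>0$. After a deformation of $J$ there is a divisor in $X$.
\end{thm}

The divisor will be a cyclic branched cover of a hypersurface $M\subset X$. By induction $M$ is symplectic away from a hole. The Lagrangian disc needed to fill this hole is only immersed in $M$, but the cover separates its double points. We use a hole whose filling does not affect embeddings in codimension two.

\begin{lem}\label{lem:trivialhole}
In each dimension $2m\geq4$ there is a hole with the following properties.
\begin{itemize}
\item[i)] $\wh H$ and $W$ are contractible, and $\wh H$ embeds in $\R^{2m}$.
\item[ii)] The almost-complex structure of $V$ extends to a structure $J_{\wh H}$ on $\wh H$.
\item[iii)] There is a diffeomorphism $\Phi\colon W\times D^2\to\wh H\times D^2$ which is the identity near $\partial W\times D^2$. Along $W\times0$, the structures $\Phi^*(J_{\wh H}\oplus i)$ and $J_W\oplus i$ are homotopic relative to the boundary.
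\end{itemize}
\end{lem}
\begin{proof}
Let $m\geq3$ and let $W$ be the standard ball. By \cite{Mur12} there is a loose Legendrian $\Lambda'$ formally isotopic to $\partial W\cap\R^m$. The trace of the formal isotopy and the disc $W\cap\R^m$ together form an embedded disc bounded by $\Lambda'$. This disc is Lagrangian for a nondegenerate two-form homotopic to the standard one relative to the boundary. A neighbourhood of the union of $\partial W$ and the disc is therefore identified with $V$, compatibly with the almost-complex structures. Let $H$ be its complement. Then $\wh H=W$, and we take $\Phi$ to be the identity.

For $m=2$ we use a cork of the kind introduced by Akbulut \cite{Akb91}. View the tight $S^1\times S^2$ as $0$-surgery on an unknot $O$, in such a way that a Legendrian core circle $\gamma_0$ is a meridian of $O$ with contact framing $0$. Let $\gamma$ be a Legendrian push-off of $\gamma_0$. In a thin standard neighbourhood of $\gamma_0$ place the Legendrian Mazur pattern $Q$. It has winding number one, $\tb=2$ and $\rot=0$, and is unknotted in $S^3$ \cite{CFHH13}. Stabilize $Q$ and $\gamma$ once positively. We obtain knots $Q'$ and $\gamma'$ with $\tb=1$ and $\tb=-1$ respectively, and with equal rotation numbers.

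Let $W$ be $S^1\times D^3$ with a Weinstein handle along $Q'$. It is contractible. Put $\Lambda'=\gamma'$. The negative end $Y$ of $V$ is overtwisted, and is the result of $0$-surgery on each of $O$, $Q$ and $\gamma$. Since $\gamma$ is a meridian of $O$, these two cancel and $Y=S^1\times S^2$. Put $H=S^1\times D^3$. Then $\wh H$ has one handle each of index $0$, $1$ and $2$, and its boundary is a homology sphere. It is therefore a Mazur manifold: it is contractible and $\wh H\times I$ is a ball. This gives i).

As $Q'$ and $\gamma'$ are homologous generators of $H_1(S^1\times S^2)$, there is a trivialization of the contact structure in which both have rotation number zero. It extends over $W$ and then over $V$, so $c_1(V)=0$ \cite{Gom98}. Choose any almost-complex structure on $\wh H$. The plane field it induces on the homology sphere $\partial W$ is homotopic to the contact structure, since both bound contractible almost-complex manifolds \cite{Gom98}. So we may assume they agree. The remaining obstruction to making it agree with the structure of $V$ lies in $H^2(V,\partial W)\cong H^2(V)\cong\Z$. Twice this obstruction is $c_1(V)=0$. This gives ii).

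The homotopy sphere $\wh H\cup\ol W$ bounds a contractible five-manifold $P$ \cite{KM63}. This is an $h$-cobordism from $W$ to $\wh H$ relative to the boundary. Apply the $s$-cobordism theorem to $P\times S^1$, using $\mathrm{Wh}(\Z)=0$, and then to $P\times D^2$. We obtain $\Phi$. The obstruction to the homotopy in iii) lies in $H^4(W,\partial W;\pi_4(SO(6)/U(3)))$, and $\pi_4(\C P^3)=0$.
\end{proof}

We can now carry out the inductive step.

\begin{prop}\label{prop:step}
Let $X$, $J$ and $a$ be as in Theorem \ref{thm:divisor}. Let $M^{2m}\subset X$ be a closed connected complex hypersurface dual to $a$, and assume that $M$ has a divisor $G'$ for the class $a|_M$. Then $X$ has a divisor after a deformation of $J$.
\end{prop}
\begin{proof}
Take the hole of Lemma \ref{lem:trivialhole}. Embed $\wh H$ in a small ball in $M\setminus G'$, away from the punctured $S^2\times S^2$ if $m=2$, and deform $J|_M$ to equal $J_{\wh H}$ there. By Proposition \ref{prop:cap}, $N=M\setminus\inte H$ is a cap with a form $\omega$ of class $a$.

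\emph{Two immersed discs.} The core of $V$ is a formal Lagrangian disc in the exact manifold $N\setminus G'$, genuine and cylindrical near its boundary. The relative Gromov--Lees $h$-principle \cite[Section 16.3]{EMi02} gives an immersed cylindrical Lagrangian disc $\Delta_0$ bounded by $\Lambda$. Move it by a Hamiltonian isotopy extending the Reeb flow on $Y$, to get a disc $\Delta_1$ whose boundary is disjoint from $\Lambda$. Either disc could be used to fill the hole if it were embedded. After a perturbation, $\Delta_0\cup\Delta_1$ has only transverse double points. Let $U\subset N\setminus G'$ be a Liouville neighbourhood of $Y\cup\Delta_0\cup\Delta_1$ as in Lemma \ref{lem:nbhd}, with Liouville form $\lambda$, and put $\wh U=H\cup U$.

Let $A$ be the space obtained by attaching two abstract $m$-discs to $H$ along $\partial\Delta_0$ and $\partial\Delta_1$. Since $\wh H$ is contractible, $A\simeq S^m$. Up to homotopy, $\wh U$ is obtained from $A$ by identifying one pair of points for each double point. So it is a wedge of $S^m$ and circles. The same description applies to $U$ with $Y$ in place of $H$, and $H_1(V)=H_1(\partial W)=0$. Hence $H^1(\wh U)\to H^1(U)$ is an isomorphism.

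Form a double cover of $\wh U$ from two copies $A\times\{0,1\}$ as follows. At a self-intersection point of $\Delta_0$ or of $\Delta_1$, glue so as to interchange the copies. At a point of $\Delta_0\cap\Delta_1$, glue so as to preserve them. In this cover,
\begin{equation}\label{eq:disjoint}
\Delta_0\times\{0\}\text{ and }\Delta_1\times\{1\}\text{ are embedded and disjoint.}
\end{equation}
Let $\mu\in H^1(\wh U;\Z_2)$ be the class of the cover.

\emph{A branched cover realizing $\mu$.} A power of $L$ is trivial off $G'$, and $H^2(\wh U;\Z)$ has no torsion. So $L$ has a unit section $e$ over $\wh U$. Choose closed one-forms $\theta_j$ on $\wh U$ representing a basis of $H^1(\wh U;2\pi\Z)$. After a gauge transformation we have, on $U$,
\[
\nabla e=-i\Bigl(\lambda+\sum_jt_j\theta_j\Bigr)e,\qquad t_j\in\R.
\]
Choose integers $m_j$ with $|m_j-kt_j|\leq1$, whose parities are the coordinates of $\mu$. Let $g_k\colon\wh U\to S^1$ satisfy $g_k^{-1}dg_k=i\sum m_j\theta_j$. Then $\sigma_k=g_ke^k$ satisfies the hypothesis of Proposition \ref{prop:donaldson}, with $\beta_k=\sum(m_j-kt_j)\theta_j$.

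Shrink $U$ by removing a collar of its positive end, and apply that proposition, with empty Legendrian and large even $k$, to the cap $N\setminus U$. The section $s$ extends over $\wh U$ without zeros, homotopic there to $g_ke^k$. Let $p\colon M_k\to M$ be the cover of Lemma \ref{lem:cover}. Over $\wh U$ it is an unbranched $\Z_k$-cover whose class is that of $g_k$ modulo $k$. It therefore factors through the double cover $\mu$. On $p^{-1}(N)$ it has a symplectic form of class $a$ which equals $p^*\omega$ over $U$.

The preimage of $H$ consists of $k$ copies of $H$. If a copy lies over $H\times\{i\}$, attach to it the lift of $\Delta_i$ which starts there. By \eqref{eq:disjoint}, and because discs are simply connected, these $k$ Lagrangian discs are embedded and pairwise disjoint. Lemma \ref{lem:fill} gives $k$ disjoint copies of $\wh H$ in $M_k$. On each, the almost-complex structure of $M_k$ is homotopic to $J_{\wh H}$ relative to the boundary. Filling all the holes produces a closed symplectic manifold $G$.

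\emph{Embedding $G$ in $X$.} The normal bundle of $M$ is $L|_M$. Identify it with a tubular neighbourhood, and deform $J$ there to the structure of bundle type in Lemma \ref{lem:cover}. Then $M_k$ is a complex hypersurface in $X$, dual to $ka$. Over each copy of $\wh H$ its tubular neighbourhood is $\wh H\times D^2$. Replace $\wh H\times0$ by $\Phi(W\times0)$. This embeds $G$ in $X$, in the same homology class. By Lemma \ref{lem:trivialhole} iii), a further deformation of $J$ makes $G$ complex, with structure tamed by its symplectic form. That form has class $a$ away from the copies of $W$, hence everywhere, because $H^2(W,\partial W)=0$.
\end{proof}

To start the induction we need a surface of the correct genus in a four-manifold.

\begin{lem}\label{lem:curve}
Let $M$ be a closed connected four-manifold, let $a,c\in H^2(M;\Z)$ with $a^2>0$ and $c$ characteristic. For some $h\geq0$ and $j\geq1$, the manifold $M\#h(S^2\times S^2)$ contains a connected surface $C$ dual to $ja$ with $\chi(C)=c\cdot C-C\cdot C$.
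\end{lem}
\begin{proof}
Choose a connected surface $C_1$ dual to $a$, and a section $u$ of its normal bundle with exactly $v=a^2$ zeros, all positive. The $j$ surfaces $y=\zeta u$, where $\zeta^j=1$, meet only at these zeros, like $j$ lines in $\C^2$. Smoothing gives a connected surface $C_j$ dual to $ja$, with
\[
\chi(C_j)=j(\chi(C_1)-v)+v(2j-j^2).
\]
This differs from the desired value $j\,c\cdot a-j^2v$ by an even number of size $O(j)$. If it is too large, add trivial handles. Otherwise we must lower the genus by some $h=O(j)$.

Near a zero of $u$ the surface is a Milnor fiber, that is, a Seifert surface $\Sigma\subset S^3$ pushed into a ball. Its genus $(j-1)(j-2)/2$ exceeds $h$ for large $j$. The Seifert form gives a quadratic form on $H_1(\Sigma;\Z_2)$. So $\Sigma$ contains $h$ disjoint curves, with connected complement, whose surface framings are even. Push copies of these curves further into the ball and do surgery on them with these framings. As the framings are even, this replaces $M$ by $M\#h(S^2\times S^2)$. The surgered circles miss the three-manifold swept out by pushing $\Sigma$, so $C_j$ is still dual to $ja$. The $h$ curves now bound disjoint framed discs, along which we compress $C_j$.
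\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisor}]
Choose a connected hypersurface $M^{2m}$, $m=n-1$, dual to $a$ and disjoint from the balls. Then $a^m[M]>0$. We are free to take the connected sum of $M$ with $S^2\times S^{2m-2}$ or $S^1\times S^{2m-1}$, embedded in a small ball of $X$. This changes $\chi(M)$ by $+2$ or $-2$, and does not change $c_m(TX-L)[M]$. So by Lemma \ref{lem:complex} we can arrange that $M$ is complex.

If $n\geq4$, then $M$ has a divisor by induction, after a deformation of $J$. Proposition \ref{prop:step} finishes the proof.

If $n=3$, we prepare $M$ before making it complex. Apply Lemma \ref{lem:curve} with $c=(c_1(X)-a)|_M$, realizing the summands inside $X$, and add one more $S^2\times S^2$ away from $C$. Make all later connected sums away from $C$ and from this summand. Once $M$ is complex it has $c_1(M)=c$, which vanishes on the extra summand. By Lemma \ref{lem:complex} we can make $C$ complex as well. With an area form of total area $2\pi\,a\cdot C>0$ it is a divisor in $M$, and Proposition \ref{prop:step} applies again.
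\end{proof}

\section{Log-symplectic structures on blow-ups}
\label{sec:log}
In this section we prove our main results. If $B\subset X$ has a complex normal bundle $\nu$, the blow-up $\Bl_BX$ is obtained by replacing $B$ with the projectivization of $\nu$.

\begin{thm}\label{thm:main}
Let $X^{2n}$, $n\geq3$, be a closed connected stably almost-complex manifold, and let $a\in H^2(X;\Z)$ satisfy $a^n\neq0$. For all large $k$ there is a submanifold $B$ dual to $k^2a^2$, with normal bundle $(L^k\oplus L^k)|_B$, such that $\Bl_BX$ admits a bona fide log-symplectic structure.
\end{thm}

We deduce this from a more precise statement, which involves the defect \eqref{eq:defect}.

\begin{thm}\label{thm:defect}
Let $X^{2n}$, $n\geq3$, be closed and connected, with a stable complex structure of defect $q\geq1$ and a class $a\in H^2(X;\Z)$ satisfying $a^n>0$. For all large $k$ there are a hypersurface $F$ dual to $ka$, and a transverse section of $L^k|_F$ with zero set $B$, such that $\Bl_BX$ admits a log-symplectic structure. Its singular locus is the mapping torus of the product of the Dehn twists along $q$ disjoint Lagrangian spheres, for a symplectic form on $F$.
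\end{thm}

The proof uses a second kind of hole, which plays the role of a negative critical point. Let $W$ be the ball $D^{2n}$ with a Weinstein $(n-1)$-handle, attached so that $W\cong S^{n-1}\times D^{n+1}$. Let $\Lambda'\subset\partial W$ be a loose Legendrian sphere meeting the belt sphere transversally in one point. We obtain one from the attaching sphere of a cancelling handle by \cite{Mur12}. Put $V=V(\Lambda')$ and
\[
H=W\cup_{\partial W}\ol V .
\]
This is $W$ with a cancelling $n$-handle attached along $\Lambda'$, so it is a ball, and $Y=\partial H$ is an overtwisted sphere. We call this a \emph{Lefschetz hole}.

In $\wh H=W\cup\ol V\cup V$ the last two pieces form the double of $V$ along $Y$. Hence $\wh H$ is obtained from $W$ by surgery on a copy of $\Lambda'$, and the belt sphere $\Sigma$ of this surgery is the double of the core of $V$. Read backwards, this says:
\begin{equation}\label{eq:surgery}
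\text{filling a Lefschetz hole is surgery on the $n$-sphere }\Sigma.
\end{equation}
Note that $\Sigma$ is the union of the Lagrangian disc used in the filling and a disc in $H$.

\begin{lem}\label{lem:holes}
If $X$ has a stable complex structure of defect $q\geq1$, it contains $q$ disjoint Lefschetz holes whose complement has an almost-complex structure compatible with their contact boundaries.
\end{lem}
\begin{proof}
The stable structure is given by a complex bundle $\mathcal E$ of rank $n$ and a stable real isomorphism with $TX$. The space $SO/SO(2n)$ is $(2n-1)$-connected with $\pi_{2n}=\Z$. So away from $q$ balls the stable isomorphism deforms to a true one, leaving an integer obstruction on each ball. These integers can be prescribed arbitrarily, subject to their sum. Twice the obstruction on a ball is the difference between the Euler numbers of $TX$ and $\mathcal E$ on it, relative to the outward normal. We choose this difference to be $2(-1)^n$ on each ball, as \eqref{eq:defect} allows. The obstruction determines the homotopy class of the almost-complex structure on the boundary sphere, through the map $\pi_{2n}(SO/SO(2n))\to\pi_{2n-1}(SO(2n)/U(n))$.

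It remains to see that a Lefschetz hole has the same description. Glue the complex bundles $TW$ and $TV$ along $\partial W$ by matching their Liouville fields. This gives a complex bundle $\mathcal E_H$ over $H$. Along $Y$ identify it with $TH$ so that the Liouville field points outwards; this is the structure compatible with a concave boundary. The bundles $TH$ and $\mathcal E_H$ agree on $W$ and, up to orientation, on $\ol V$. At both ends of $\ol V$ the identifications differ by the reflection in the Liouville direction. After adding a trivial line, a rotation moves this reflection to that line. Hence the identification along $Y$ extends to a stable isomorphism over $H$.

Now count the zeros of the Liouville fields, viewed as a section of $\mathcal E_H$. Those in $W$ contribute $\chi(W)=1-(-1)^n$. The one in $V$ contributes $-(-1)^n$, as the orientation is reversed. The total is $1-2(-1)^n$, while $\chi(H)=1$. So the difference is $2(-1)^n$, as required.
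\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
Let $H_1,\dots,H_q$ be the holes of Lemma \ref{lem:holes}, with attaching spheres $\Lambda_i\subset\partial H_i$. By Theorem \ref{thm:divisor} and Proposition \ref{prop:cap}, their complement $N$ is a cap with a form of class $a$.

\emph{Joining the holes to a hypersurface.} The boundary of $N$ consists of spheres. So over a collar $L$ has a unit section with connection form $-i\lambda$, and its powers satisfy the hypothesis of Proposition \ref{prop:donaldson} with $\beta_k=0$. The spheres $\Lambda_i$ are simply connected because $n\geq3$. We obtain symplectic submanifolds $B\subset F\subset N$ and disjoint Lagrangian cylinders $K_i$, which miss $B$. The cylinder $K_i$ runs from $\Lambda_i$ to a Lagrangian sphere $S_i\subset F$ and does not otherwise meet $F$. The section defining $F$ extends over the holes without zeros, so $F$ is dual to $ka$.

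The normal bundle of $B$ is the sum of its normal bundle in $F$ and the normal bundle of $F$, and both are $L^k|_B$. Perform a small symplectic blow-up along $B$ \cite{McD84}, using a neighbourhood with structure group $U(1)\times U(1)$ in which $F$ is the first summand. Write $N^\sharp\subset X^\sharp=\Bl_BX$ for the result. The cylinders $K_i$ are unaffected. The proper transform of $F$, again denoted by $F$, is symplectic. Its normal bundle is $L^k\otimes\mathcal O(-B)$, which is trivial.

We claim that $F$ has a symplectic product neighbourhood $F\times D^2_\varepsilon$ in which
\begin{equation}\label{eq:normalform}
K_i=S_i\times[0,\varepsilon).
\end{equation}
Along $S_i$ the tangent space of $K_i$ is the sum of $TS_i$ and a real line in the symplectic normal bundle of $F$. Since $S_i$ is simply connected, we can trivialize that bundle so that the inward direction on this line is the positive real axis. Choose a smooth tubular neighbourhood which satisfies \eqref{eq:normalform} and is symplectic along $F$. Both $\omega$ and the product form vanish on $S_i\times[0,\varepsilon)$, which is invariant under radial contraction. So the primitive of their difference given by the radial homotopy vanishes on it too. The Moser vector field is then tangent to this Lagrangian, and the claim follows.

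\emph{Filling the holes.} Let $E\to D^2$ be the symplectic Lefschetz fibration with fiber $F$ and vanishing cycles $S_1,\dots,S_q$, parametrized by the $\Lambda_i$. We use the construction of \cite[Section 1]{Sei03}, which is local near the spheres and so applies to a closed fiber. As the spheres are disjoint, we can place all critical points in one fiber. The Lagrangian thimbles $T_i$ over a path to an interior reference fiber are then disjoint discs. The argument above puts them in the form \eqref{eq:normalform} near that fiber.

Form the symplectic sum $N^\sharp\#_FE$ \cite{Gom95}. Its gluing map $(\varrho,\phi)\mapsto(\sqrt{\varepsilon^2-\varrho^2},-\phi)$ preserves the positive real axis. So $K_i$ and $T_i$ fit together to an embedded cylindrical Lagrangian disc $\Delta_i$ bounded by $\Lambda_i$, and these discs are disjoint. Use them to fill the $q$ holes by Lemma \ref{lem:fill}. The result is a compact symplectic manifold $X_+$ which agrees with $E$ near its boundary $Z=\partial E$.

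\emph{The log-symplectic form.} The manifold $Z$ is the mapping torus of the product of the Dehn twists along the $S_i$. Let $\sigma$ be the restriction of the symplectic form to $Z$, and let $\theta$ be the pullback of an angular form on $\partial D^2$. Then $\theta\wedge\sigma^{n-1}\neq0$. By the coisotropic neighbourhood theorem, the symplectic form equals $dt\wedge\theta+\sigma$ on a collar $\{t\leq0\}$, for the appropriate sign of $\theta$.

Put $X'=X_+\cup_Z\ol E$, and let $x$ be a coordinate across $Z$ with $t=-|x|$ on both sides. Choose a function $h$ on $(0,\infty)$ with $h'<0$, equal to $-\log x$ near $0$ and to $-x$ outside a small interval. The form
\[
d\bigl(h(|x|)\bigr)\wedge\theta+\sigma
\]
is symplectic off $Z$. It agrees with the given forms on $X_+$ and $E$ away from $Z$, and equals $-d\log|x|\wedge\theta+\sigma$ near $Z$. Its inverse is a log-symplectic structure on $X'$ with singular locus $Z$ \cite{GMP14}.

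\emph{The diffeomorphism type.} It remains to show that $X'\cong X^\sharp$. Before the holes are filled, our closed manifold is
\[
X''=X^\sharp\#_F\,(E\cup_Z\ol E).
\]
The manifold $E$ is $F\times D^2$ with $q$ handles of index $n$, whose cores lie in the thimbles $T_i$. Its double is therefore obtained from $F\times S^2$ by surgery on $q$ spheres of dimension $n-1$. The belt spheres $\Sigma'_i$ of these surgeries are the doubles of the cocores. Since $X^\sharp\#_F(F\times S^2)\cong X^\sharp$, the manifold $X''$ is obtained from $X^\sharp$ by $q$ surgeries with belt spheres $\Sigma_i'$.

By \eqref{eq:surgery}, $X'$ is obtained from $X''$ by surgery on $q$ disjoint $n$-spheres $\Sigma_i$, where $\Sigma_i$ is the union of $\Delta_i$ and a disc in $H_i$. The only points of $\Sigma_i\cap\Sigma_j'$ are those where the core of the $i$th handle of $E$ meets the cocore of the $j$th. There is one transverse such point if $i=j$, and none otherwise. So the traces of the two sets of surgeries consist of geometrically cancelling handles, and together form a product cobordism from $X^\sharp$ to $X'$.
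\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Orient $X$ so that $a^n>0$. A stable complex structure exists for either orientation. By Theorem \ref{thm:defect} it suffices to find one of positive defect.

For $\xi\in\widetilde K(X)$, adding $\xi-\ol\xi$ to a stable complex structure does not change the underlying stable real bundle. Let $\ell\geq3$ be the largest odd number not exceeding $n$, and take $\xi=(L-1)^\ell$. Rationally, $\xi-\ol\xi$ has Chern character $2a^\ell$, hence total Chern class $1+2(\ell-1)!\,a^\ell$. Adding $j\in\Z$ copies of it changes $c_n$ by $2j(\ell-1)!\,a^\ell c_{n-\ell}$. If $n$ is odd, then $a^\ell c_{n-\ell}=a^n\neq0$. If $n$ is even, we first add $L-\ol L$ if necessary, to arrange that $a^{n-1}c_1\neq0$. In both cases a suitable $j$ makes $q$ positive.
\end{proof}

\begin{cor}\label{cor:six}
Let $X$ be a closed connected oriented six-manifold whose cubic form is not identically zero. Then $X$ has a log-symplectic blow-up along a surface if and only if $W_3(X)=0$.
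\end{cor}
\begin{proof}
If $W_3(X)=0$ then $X$ is almost-complex \cite{Wal66}. There is a class with $a^3\neq0$, so Theorem \ref{thm:main} applies. Conversely, if $\Bl_BX$ is log-symplectic it is stably almost-complex, so $W_3$ vanishes on $X\setminus B$. As $B$ has codimension four, the map $H^3(X;\Z)\to H^3(X\setminus B;\Z)$ is injective. Hence $W_3(X)=0$.
\end{proof}

\end{document}
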